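# Multiple-SLE$_\kappa$ connectivity weights for polygons with many sides

Claude

*Autonomous unpublished manuscript*

**Abstract.** Connectivity weights, or pure partition functions, give the probabilities that the curves of a multiple-SLE$_\kappa$ process in a $2N$-sided polygon join in a prescribed way. We determine the size of every connectivity weight, for all $N$ and all $\kappa\in(0,8)$. If the vertices are separated by at least a power of $1/N$, then the logarithm of the weight equals $-\pi/\kappa$ times the extremal length of the connectivity, with an error $O(N\log^2N)$ that is uniform over all connectivities. For macroscopic connectivities the main term has order $N^2$. It follows that the crossing patterns of critical percolation and of the critical Ising and FK-Ising models in a regular polygon obey a large deviation principle at speed $N^2$, with extremal length as the rate function. The proof continues the weights to imaginary $\kappa$, where the underlying Knizhnik–Zamolodchikov evolution is unitary, and applies the Phragmén–Lindelöf principle.

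## I. Introduction

This article estimates the multiple-SLE$_\kappa$ connectivity weights uniformly in the number of curves. In this introduction, we recall how these functions give crossing probabilities, list the known facts that we use, and state our results.

A critical lattice model in a $2N$-sided polygon with alternating boundary conditions has $N$ interfaces. They join the vertices pairwise in one of $C_N$ planar *connectivities* $\alpha$, where $C_N$ is the Catalan number. For percolation in a rectangle, Cardy's formula [4] gives the probability of either connectivity. In general, we map the polygon conformally onto the upper half-plane $\mathbb H$, so that its vertices form a point $\boldsymbol x\in\Omega_0=\{x_1<\dots<x_{2N}\}$, and we consider the system

$$\Big[\frac\kappa4\partial_j^2+\sum_{l\ne j}\Big(\frac{\partial_l}{x_l-x_j}-\frac{(6-\kappa)/2\kappa}{(x_l-x_j)^2}\Big)\Big]Z=0,\qquad 1\le j\le 2N,\tag{1}$$

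$$\sum_l\Big[x_l^{\,r}\partial_l+r\,\frac{6-\kappa}{2\kappa}\,x_l^{\,r-1}\Big]Z=0,\qquad r=0,1,2.\tag{2}$$

Let $\mathcal S_N$ be the space of real solutions that grow at most polynomially in the distances $|x_i-x_j|$ and their reciprocals. The following is known for $\kappa\in(0,8)$.

1. We have $\dim\mathcal S_N=C_N$. For $Z\in\mathcal S_N$, the limit
$$\bar\ell_jZ=\lim_{x_{j+1}\to x_j}(x_{j+1}-x_j)^{6/\kappa-1}Z\tag{3}$$
exists and is an element of $\mathcal S_{N-1}$ in the other $2N-2$ variables. Removing the arcs of $\alpha$ one at a time by such limits gives a functional $[\mathscr L_\alpha]$ that does not depend on the order of removal. These functionals form a basis of $\mathcal S_N^*$ [2]. The *connectivity weights* $\Pi_\alpha$ are the dual basis:
$$[\mathscr L_\alpha]\Pi_\beta=\delta_{\alpha\beta}.\tag{4}$$

2. There are solutions $\mathcal F_\beta\in\mathcal S_N$ with
$$[\mathscr L_\alpha]\mathcal F_\beta=n^{l(\alpha,\beta)},\qquad n=-2\cos(4\pi/\kappa),\tag{5}$$
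where $l(\alpha,\beta)$ counts the loops formed by $\alpha$ and the mirror image of $\beta$. If $\beta$ joins $j$ to $j+1$, then $(x_{j+1}-x_j)^{6/\kappa-1}\mathcal F_\beta$ is analytic at $x_{j+1}=x_j$ [2, parts III and IV].

3. Every $\Pi_\alpha$ is positive [6–8].

The partition function $\sum_\beta a_\beta\Pi_\beta$ with $a_\beta>0$ has the associated *crossing probabilities* [1, 3]

$$P_\alpha=\frac{a_\alpha\Pi_\alpha}{\sum_\beta a_\beta\Pi_\beta}.\tag{6}$$

With $a_\beta=1$, they are the continuum crossing probabilities of triangular-lattice percolation ($\kappa=6$) [9], the critical Ising model ($\kappa=3$) [10], and free-field level lines ($\kappa=4$) [6]. With $a_\beta=n^{l(\beta,\beta_0)}$, they are those of the FK-Ising model ($\kappa=16/3$) with exterior wiring $\beta_0$ [11].

Flores, Simmons, and Kleban [1] found contour-integral formulas for all weights with $N\le4$ and for the rainbow weights. Other formulas appear in [2, 5, 12]. For large $N$, the known formulas involve oscillatory multiple integrals whose size is not apparent.

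Asymptotic results exist in other regimes. Aizenman [13] showed that the logarithm of the probability of many percolation clusters crossing a rectangle has the order of minus the square of their number. The constant for long rectangles comes from the half-plane arm exponents [14, 15]. Del Monaco and Schleißinger [18] let $N\to\infty$ for curves with one common target.

Closest to our work, Peltola and Wang [16] found the limit of $\kappa\log\Pi_\alpha$ as $\kappa\to0$ with $N$ fixed, and Alberts, Byun, Kang, and Makarov [17] put it in closed form. To our knowledge, the leading behavior of a general weight for fixed $\kappa$ and large $N$ has not been determined before.

To state it, we take $0<\delta\le1/2$ and call $\boldsymbol x$ *$\delta$-separated* if $|x_j|\le1$ and $x_{j+1}-x_j\ge\delta$ for all $j$. After scaling, every configuration has this property for some $\delta$. Put $\Lambda=\log(1/\delta)$, and let $B_j$ be the half-disk of radius $\delta/4$ at $x_j$. The *extremal length* of $\alpha$, in the sense used for systems of curves [19], is

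$$\operatorname{Ext}_\alpha=\sup_\rho\frac{\big(\sum_{\{a,b\}\in\alpha}\operatorname{dist}_\rho(B_a,B_b)\big)^2}{\int_{\mathbb H}\rho^2}.\tag{7}$$

The supremum is over Borel metrics $\rho(z)|dz|$ on $\mathbb H$ of finite positive area.

**Theorem 1.** *For each $\kappa\in(0,8)$ there is a constant $C$ such that, for all $N$, $\alpha$, $\delta$, and $\delta$-separated $\boldsymbol x$,*

$$-CN\Lambda\log 2N\le\log\Pi_\alpha(\boldsymbol x)+\frac\pi\kappa\operatorname{Ext}_\alpha\le CN\Lambda.\tag{8}$$

*If $|\log a_\beta|\le aN$ for all $\beta$, then, with a constant depending only on $\kappa$ and $a$,*

$$\log P_\alpha=-\frac\pi\kappa\operatorname{Ext}_\alpha+O(N\Lambda\log2N).\tag{9}$$

Thus the model enters the leading term only through the factor $1/\kappa$. For example, each Ising crossing probability is the square of the corresponding percolation probability, to within the error in (9).

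We obtain Theorem 1 from an algebraic approximation, which rests on a theorem of Eremenko and Gabrielov [20].

4. For each $\boldsymbol x\in\Omega_0$ and each $\alpha$, there is a unique real rational function $R(z)=z+O(1/z)$ of degree $N+1$ with critical points $x_1,\dots,x_{2N}$ such that $R^{-1}(\mathbb R\cup\infty)\cap\mathbb H$ consists of $N$ disjoint *chords* with connectivity $\alpha$. It depends analytically on $\boldsymbol x$. The chords cut $\mathbb H$ into $N+1$ *faces*, and $R$ maps each closed face homeomorphically onto a closed half-plane, including $\infty$.

Write $R=p/q$ with $p$ and $q$ monic. With $\operatorname{Res}$ the resultant, put

$$U_\alpha=\tfrac12\log\Delta-\log|\operatorname{Res}(p,q)|-N\log4,\qquad\Delta=\prod_{i<j}(x_j-x_i).\tag{10}$$

**Theorem 2.** *In the setting of Theorem 1,*

$$\Big|\log\Pi_\alpha(\boldsymbol x)-\frac4\kappa U_\alpha(\boldsymbol x)\Big|\le CN\Lambda.\tag{11}$$

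Up to an additive constant, $4U_\alpha$ is the $\kappa\to0$ limit of [16, 17]. So Theorem 2 says that this limit governs every speed once $N$ is large.

The regular $2N$-gon is conformally the unit disk $\mathbb D$ with vertices $z_j=e^{i\theta_j}$, where $\theta_j=\pi(2j-2N-1)/2N$. We may take $x_j=\tan(\theta_j/2)/2N$ and $\delta=1/(2N^2)$, so the error in (9) is $O(N\log^2N)$.

Let $\mu_\alpha$ be the uniform probability measure on the $2N$ ordered pairs $(z_a,z_b)$ joined by $\alpha$. Let $\mathcal M$ be the set of weak limits of such measures along sequences with $N\to\infty$. These limits are measured laminations of the disk. For $\mu\in\mathcal M$, put

$$\mathcal E(\mu)=\sup_\rho\frac{\big(\int\operatorname{dist}_\rho\,d\mu\big)^2}{\int_{\mathbb D}\rho^2},\tag{12}$$

where $\rho\ge0$ is continuous on $\overline{\mathbb D}$. Put $\mathcal E=\infty$ off $\mathcal M$.

**Theorem 3.** *Let $\kappa\in(0,8)$, and let $\alpha$ have the law (6) in the regular $2N$-gon, with $|\log a_\beta|\le aN$. As $N\to\infty$, the measures $\mu_\alpha$ satisfy the large deviation principle in the weak topology, with speed $N^2$ and rate function $(\pi/\kappa)\mathcal E$.*

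The theorem covers the four models listed under (6), with the continuum limit taken first. For the rainbow connectivity, which joins $j$ to $2N+1-j$, we find explicitly that

$$\log P_{\text{rainbow}}=-\frac{14\,\zeta(3)}{\pi^2\kappa}N^2+O(N\log^2N).\tag{13}$$

In section II, we prove these results, and in section III, we summarize them. Appendix A contains local estimates for $p$ and $q$. Appendix B shows that the extremal lengths (7) converge to (12).

## II. Analysis

The argument has two parts. In sections II A–II D, we realize $\Pi_\alpha$ as one component of a vector that is analytic in
$$k=4/\kappa,$$
and we bound this vector on the half-plane $\operatorname{Re}k\ge0$. This gives Theorem 2. In sections II E and II F, we compare $U_\alpha$ with extremal length and deduce the remaining results.

Constants $C$ depend at most on $\kappa$. We write $f\lesssim g$ if $f\le\delta^{-C}g$, and $f\approx g$ if also $g\lesssim f$. Separation implies $N\le\delta^{-2}$. When $\alpha$ joins $j$ to $j+1$, we write $\alpha'$ for $\alpha$ with this arc deleted, and we put $\varepsilon=x_{j+1}-x_j$. The empty connectivity has $R=z$ and $U=0$.

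### A. Real rational functions

Let $w=p'q-pq'=\prod_j(z-x_j)$. We call $\boldsymbol x$ *generic* if no critical value of $R$ is infinite. Then the roots $u$ of $q$ are simple and differ from the $x_j$. Generic points are dense, since a real Möbius map near the identity can send to infinity a point whose image under $R$ is not a critical value.

The functions $p/\sqrt w$ and $\psi=q/\sqrt w$ solve $\psi''=T\psi$, where $-2T$ is the Schwarzian derivative of $R$. It has the form

$$T(z)=\sum_j\Big[\frac{3}{4(z-x_j)^2}+\frac{E_j}{z-x_j}\Big],\qquad T(z)=O(z^{-4})\text{ at }\infty,\tag{14}$$

with real coefficients $E_j=E_j^\alpha(\boldsymbol x)$. For generic $\boldsymbol x$, the residues of $\psi''/\psi$ at $x_j$ and at $u$ give

$$E_j=\frac12\sum_{l\ne j}\frac1{x_j-x_l}-\sum_u\frac1{x_j-u},\qquad\frac{q''(u)}{q'(u)}=\frac{w'(u)}{w(u)}.\tag{15}$$

Insert $|\operatorname{Res}(p,q)|=\prod_u|w(u)/q'(u)|$ into (10). By the second equation in (15), the result is stationary in each $u$. The first equation then gives

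$$\partial_jU_\alpha=E_j^\alpha,\tag{16}$$

which extends to all $\boldsymbol x$ by continuity. Near $x_j$, a solution $(z-x_j)^{-1/2}(1+c_1(z-x_j)+\cdots)$ must have $c_1=-E_j$. The next order of its expansion gives

$$E_j^2=\sum_{l\ne j}\Big[\frac3{4(x_j-x_l)^2}+\frac{E_l}{x_j-x_l}\Big].\tag{17}$$

The following flow is the SLE$_0$ flow of [16, 17]. We need its behavior at the final time.

**Lemma 4.** *Let $\alpha$ join $j$ to $j+1$, and let $\boldsymbol x$ be generic. There is a path $\boldsymbol x(t)\in\Omega_0$, $0\le t<\tau$, starting at $\boldsymbol x$, with*

$$\dot x_j=2E_j^\alpha,\qquad\dot x_l=\frac1{x_l-x_j}\quad(l\ne j).\tag{18}$$

*As $t\to\tau$, the points $x_j$ and $x_{j+1}$ tend to one point $\xi$, and the others tend to a configuration $\boldsymbol x'$ of distinct points different from $\xi$. Moreover, for $l\neq j,j+1$,*

$$\varepsilon E_j^\alpha\to\tfrac32,\qquad E_l^\alpha\to E_l^{\alpha'}(\boldsymbol x'),\qquad U_\alpha+\tfrac32\log\varepsilon\to U_{\alpha'}(\boldsymbol x').\tag{19}$$

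*Proof.* Let $g_t(z)=z+t/z+\cdots$ be the Loewner maps of the chord from $x_j$ to $x_{j+1}$. Let $x_j(t)$ be the driving function, and put $x_l(t)=g_t(x_l)$ for $l\ne j$.

By reflection, $R_t=R\circ g_t^{-1}$ is rational. The chord meets $\mathbb R$ at right angles, so the two images of its base are not critical points, while the image of its tip is. Hence $R_t$ is the function of item 4 for $\alpha$ and $\boldsymbol x(t)$. Likewise, $R_\tau$ is the function for $\alpha'$ and $\boldsymbol x'=(g_\tau(x_l))_{l\ne j,j+1}$. The points $x_j(t)$ and $x_{j+1}(t)$ tend to $\xi=g_\tau(x_{j+1}+)$.

Loewner's equation gives $\partial_tR_t=-R_t'/(z-x_j(t))$, so $R_t$ and its simple critical points are $C^1$ in $t$. Near $x_j$, we have $R_t'=\psi^{-2}\propto(z-x_j)(1+2E_j(z-x_j)+\cdots)$. Comparing linear terms gives $\dot x_j=2E_j$. This holds by continuity also at the single time, if any, when the tip is a pole.

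The critical values of $R_\tau$ and the value $R_\tau(\xi)=R(x_{j+1})$ are finite. Since $R_t\to R_\tau$ near infinity and $w_t\to(z-\xi)^2w_\tau$, we have $q_t\to(z-\xi)q_\tau$, with $q_\tau(\xi)\ne0$. So exactly one root $u_0$ tends to $\xi$. By (15),
$$\frac1{u_0-x_j}+\frac1{u_0-x_{j+1}}=O(1),\qquad\text{hence}\qquad u_0=\frac{x_j+x_{j+1}}2+O(\varepsilon^2).$$
The first two limits in (19) now follow from (15). The third follows from
$$|\operatorname{Res}(p_t,q_t)|\sim\tfrac14\varepsilon^2\,|w_\tau(\xi)\operatorname{Res}(p_\tau,q_\tau)|,\qquad\Delta(\boldsymbol x(t))\sim\varepsilon\, w_\tau(\xi)^2\Delta(\boldsymbol x').\qquad\blacksquare$$

### B. Connectivity weights from the Knizhnik–Zamolodchikov equations

Let $V_N$ be the complex span of the polynomials $\prod_{\{a<b\}\in\alpha}(t_b-t_a)$. This is the space of $\mathfrak{sl}_2$ invariants in $(\mathbb C^2)^{\otimes2N}$, and it has dimension $C_N$. Declaring the monomials orthonormal gives a bilinear form $(\cdot,\cdot)$ and a Hermitian norm $\|\cdot\|$. With $\sigma_{jl}$ exchanging $t_j$ and $t_l$, the Gaudin operators are

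$$H_j=\sum_{l\ne j}\frac{\omega_{jl}}{x_j-x_l},\qquad\omega_{jl}=\sigma_{jl}-\tfrac12.\tag{20}$$

They are real, symmetric, and commuting. We use one more known result [21, 22].

5. For each $\boldsymbol x\in\Omega_0$, the joint eigenvalues of $H_1,\dots,H_{2N}$ on $V_N$ are the $C_N$ distinct vectors $(E_1^\alpha,\dots,E_{2N}^\alpha)$.

Let $e_\alpha(\boldsymbol x)$ be corresponding real unit eigenvectors, analytic in $\boldsymbol x$. By item 5, the operators $H_j$ also satisfy (17). Furthermore, $\sum_jH_j/(z-x_j)=\sum_{j<l}\omega_{jl}/((z-x_j)(z-x_l))$ and $\|\omega_{jl}\|\le3/2$, so

$$|T(z)|\le\tfrac34m(z)^2,\qquad m(z)=\sum_j|z-x_j|^{-1}.\tag{21}$$

For $k\in\mathbb C$, let $\mathcal K_N(k)$ be the space of solutions $\Psi:\Omega_0\to V_N$ of the Knizhnik–Zamolodchikov (KZ) equations

$$\partial_j\Psi=kH_j\Psi,\qquad1\le j\le2N.\tag{22}$$

This system is flat, so $\dim\mathcal K_N(k)=C_N$. For $\Phi\in\mathcal K_N(-k)$ and $\Psi\in\mathcal K_N(k)$, the pairing $(\Phi,\Psi)$ is independent of $\boldsymbol x$.

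Next we describe the solutions near $\varepsilon=0$. Put $s_j=(t_{j+1}-t_j)/\sqrt2$. The operator $\omega_{j,j+1}$ equals $-3/2$ on $s_jV_{N-1}$ and $1/2$ on its orthogonal complement. Also, $\omega_{jl}+\omega_{j+1,l}$ annihilates $s_jV_{N-1}$ for $l\ne j,j+1$.

If $2k\notin\{-1,-2,\dots\}$, then each $\Phi'\in\mathcal K_{N-1}(-k)$ determines a unique $\iota_j\Phi'\in\mathcal K_N(-k)$ of the form

$$\iota_j\Phi'=\varepsilon^{3k/2}\big(s_j\Phi'+\varepsilon\phi_1+\varepsilon^2\phi_2+\cdots\big).\tag{23}$$

Indeed, the equation in $\varepsilon$ determines $\phi_r$ by inverting an operator with eigenvalues $r$ and $r+2k$. The resulting Frobenius series converges and is holomorphic in $k$ and in the other variables. By flatness, its defect in any of the other KZ equations is again such a series solution in $\varepsilon$. The leading coefficient of the defect vanishes by the preceding paragraph, so the defect is zero.

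Now let $\operatorname{Re}k>0$ and $\Psi\in\mathcal K_N(k)$. The vector $\varepsilon^{3k/2}\Psi$ solves a linear equation in $\varepsilon$ with coefficient $k(\omega_{j,j+1}+\frac32)/\varepsilon+O(1)$. So it converges as $\varepsilon\to0$ to an element of $s_jV_{N-1}$, which we write as $s_j\,\ell_j\Psi$.

By (23), $(\iota_j\Phi',\Psi)=(\Phi',\ell_j\Psi)$. Hence $\ell_j$ is the transpose of $\iota_j$, and it maps $\mathcal K_N(k)$ onto $\mathcal K_{N-1}(k)$. The equation in $\varepsilon$ has $C_N-C_{N-1}$ independent solutions of the form $\varepsilon^{k/2}$ times a holomorphic function, by the same Frobenius recursion. Counting dimensions shows that every element of $\ker\ell_j$ has this form.

That the substitution $\boldsymbol t=\boldsymbol x$ turns KZ equations into null-state equations is known in conformal field theory [23]. We need an explicit inverse to this substitution.

**Lemma 5.** *For real $k>1/2$, the map $\Psi\mapsto Z_\Psi=\Psi|_{\boldsymbol t=\boldsymbol x}$ is an isomorphism from the real elements of $\mathcal K_N(k)$ onto $\mathcal S_N$. It satisfies*
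$$\bar\ell_jZ_\Psi=b_NZ_{\ell_j\Psi},\qquad b_N=\frac{k(N+1)-1}{\sqrt2\,(2k-1)}.$$

*Proof.* The vector $\hat\Psi=\Delta^{-k/2}\Psi$ solves

$$\partial_j\hat\Psi=-k\sum_{l\ne j}\frac{(1-\sigma_{jl})\hat\Psi}{x_j-x_l}.\tag{24}$$

With $D_j=\partial/\partial t_j$, we have $1-\sigma_{jl}=(t_j-t_l)(D_j-D_l)+(t_j-t_l)^2D_jD_l$ on polynomials that are affine in each variable. For a set $S$ of indices, put $F_S=(\prod_{l\in S}D_l)\hat\Psi|_{\boldsymbol t=\boldsymbol x}$, and put $F=F_\emptyset$. Translation invariance and homogeneity in $\boldsymbol t$ give
$$\sum_{l\notin S}F_{S\cup l}=0,\qquad\sum_{l\notin S}x_lF_{S\cup l}=(N-|S|)F_S.$$

Let $j\notin S$, and apply $\prod_{l\in S}D_l$ to the sum in (24). A term with $l\notin S$ gives $F_{S\cup j}-F_{S\cup l}+(x_j-x_l)F_{S\cup j\cup l}$, and these terms add up to $(N+1)F_{S\cup j}$. A term with $l\in S$ gives $(F_S-F_{(S\setminus l)\cup j})/(x_j-x_l)-F_{S\cup j}$. Therefore,

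$$\partial_jF_S=\big[1-k(N+1-|S|)\big]F_{S\cup j}+k\sum_{l\in S}\frac{F_{(S\setminus l)\cup j}-F_S}{x_j-x_l}.\tag{25}$$

In the same way, $\partial_jF_{\{j\}}=-k\sum_{l\neq j}(F_{\{j\}}-F_{\{l\}})/(x_j-x_l)$. Together with (25) for $S=\emptyset$, this gives

$$\partial_j^2F+k\sum_{l\ne j}\frac{\partial_jF-\partial_lF}{x_j-x_l}=0,\tag{26}$$

which is (1) for $Z_\Psi=\Delta^{k/2}F$.

On $V_N$, we have $\sum_{l\ne j}\omega_{jl}=-3/2$. So (22) makes $\Psi$ Möbius covariant with weight $3k/4$ in each $x_j$. It has weight $-1/2$ in each $t_j$, and (2) follows. If we change one gap $x_{j+1}-x_j$ and fix the others, then (22) bounds the logarithmic derivative of $\|\Psi\|$ by a constant over that gap. This gives polynomial growth, so $Z_\Psi\in\mathcal S_N$.

For $|S|<N$, the bracket in (25) is at most $1-2k<0$. Hence $F$ determines all $F_S$, and therefore $\Psi$. So the map is injective, and it is bijective by item 1.

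Finally, $F_{\{j+1\}}=\varepsilon^{-2k}\big((\Delta/\varepsilon)^{-k/2}Z_{\ell_j\Psi}/\sqrt2+o(1)\big)$. Integrating $\partial_{j+1}F=[1-k(N+1)]F_{\{j+1\}}$ in $\varepsilon$ gives the formula for $\bar\ell_j$. $\blacksquare$

Starting from the constant $1$, we insert the arcs of $\alpha$ one at a time by (23) and obtain $\Phi_\alpha(k)\in\mathcal K_N(-k)$. For real $k>1/2$, Lemma 5 gives

$$[\mathscr L_\alpha]Z_\Psi=b_1\cdots b_N\,(\Phi_\alpha,\Psi).\tag{27}$$

By item 1, $\Phi_\alpha$ is independent of the order of insertion for these $k$. By analytic continuation, this holds for all $k$ where it is defined.

### C. Bounds for complex speeds

**Lemma 6.** *If $\operatorname{Re}k\ge0$, then the $\Phi_\alpha(k)$ form a basis of $\mathcal K_N(-k)$. If $\operatorname{Re}k=0$, then the dual basis $\Psi_\alpha(k)\in\mathcal K_N(k)$ satisfies $\|\Psi_\alpha\|\le(2N)^N$ throughout $\Omega_0$.*

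*Proof.* We treat the open half-plane first, then compute a Gram matrix, and then treat the imaginary axis.

*The case $\operatorname{Re}k>0$.* Suppose that $\Psi\in\mathcal K_N(k)$ pairs to zero with every $\Phi_\alpha$. Then each $\ell_j\Psi$ pairs to zero with every $\Phi_{\alpha'}$, so it vanishes by induction on $N$. Hence $\hat\Psi$ is holomorphic across each wall $x_j=x_{j+1}$ of $\Omega_0$, and it is fixed by $\sigma_{j,j+1}$ on that wall. By uniqueness of the Frobenius series, $\hat\Psi$ is invariant near the wall under the simultaneous exchange of $(x_j,t_j)$ and $(x_{j+1},t_{j+1})$.

So all generators of the braid group fix $\hat\Psi$. It therefore continues to a single-valued, permutation-equivariant function of distinct complex points. This function extends across the hyperplanes $x_i=x_j$, and by Hartogs' theorem it is entire. But (24) makes it homogeneous of degree $-kN(N+1)$, which has negative real part. So $\Psi=0$.

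*The Gram matrix.* We claim that

$$\big(\Phi_\alpha(k),\Phi_\beta(-k)\big)=(-2\cos\pi k)^{\,l(\alpha,\beta)-N},\qquad2k\notin\mathbb Z\setminus\{0\}.\tag{28}$$

By analyticity, we may take $k>1/2$ irrational. Write $\mathcal F_\beta=Z_\Psi$, and let $\beta$ join $j$ to $j+1$. Using (23) with $-k$ in place of $k$, decompose $\Psi=\iota_j\ell_j\Psi+\Psi_2$ with $\Psi_2\in\ker\ell_j$. The two terms are analytic functions of $\varepsilon$ times $\varepsilon^{-3k/2}$ and $\varepsilon^{k/2}$, respectively. Item 2 forces $Z_{\Psi_2}=0$, so $\Psi_2=0$.

Also, $\bar\ell_j\mathcal F_\beta=n\mathcal F_{\beta'}$ by (5). By induction, $\Psi$ is a nonzero multiple of $\Phi_\beta(-k)$. Now (5) and (27) give (28) up to a factor depending only on $\beta$. This factor is one, because the left side equals one for $\alpha=\beta$ by (23).

*The case $\operatorname{Re}k=0$.* Here $\Phi_\beta(-k)$ is the complex conjugate of $\Phi_\beta(k)$. With $\theta=e^{-\pi|k|}\le1$, (28) says that the vectors $\Phi_\beta(k)$ have the Hermitian Gram matrix $(-\theta/(1+\theta^2))^{N-l(\alpha,\beta)}$ at every $\boldsymbol x$.

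We compare them with the usual spin realization of the Temperley–Lieb diagrams. Take the words of length $2N$ in $\uparrow,\downarrow$ as an orthonormal basis, and put
$$v_\beta=\bigotimes_{\{a<b\}\in\beta}\big(\uparrow_a\downarrow_b-\theta\downarrow_a\uparrow_b\big).$$
A word common to $v_\alpha$ and $v_\beta$ orients their loops. A loop with $2r$ arcs has turning number $\pm1$, so its two orientations contribute $(-\theta)^{r-1}+(-\theta)^{r+1}$. Thus the vectors $(1+\theta^2)^{-N/2}v_\beta$ have the same Gram matrix as the $\Phi_\beta$.

Now rewrite any word by repeatedly applying
$$\uparrow_a\downarrow_b=\theta\downarrow_a\uparrow_b+\big(\uparrow_a\downarrow_b-\theta\downarrow_a\uparrow_b\big)$$
to the first pair $\uparrow\downarrow$ of consecutive unpaired letters. The second term pairs $a$ with $b$ by an arc. The process ends with products of noncrossing arcs that cover no unpaired letter, with the unpaired letters reading $\downarrow\cdots\downarrow\uparrow\cdots\uparrow$. By bracket matching, there are $2^{2N}$ such products. They span, so they form a basis, and this basis contains the $v_\beta$.

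Each term produced from a given word has coefficient at most one. It is determined by which of the original letters end up paired with each other. So all words together produce at most $(2N-1)!!\le N^N$ fully paired terms (compare [25]). Hence the coefficient of $v_\alpha$ in a unit vector has modulus at most $N^N$. Therefore the $\Phi_\beta$ are independent, and $\|\Psi_\alpha\|\le2^{N/2}N^N$. $\blacksquare$

The second assertion of the next lemma is a quasiclassical limit of the kind studied in [24]. The first assertion is an exact inequality.

**Lemma 7.** *Put $A_\alpha=e^{kU_\alpha}\Phi_\alpha(k)$. Then $\|A_\alpha\|\le1$ for $\operatorname{Re}k\ge0$. As $k\to+\infty$ with $\boldsymbol x$ fixed, $|(e_\beta,A_\alpha)|\to\delta_{\alpha\beta}$.*

*Proof.* We use induction on $N$. By (16), $\partial_lA_\alpha=k(E_l^\alpha-H_l)A_\alpha$. Both $H_j$ and $E_j^\alpha$ satisfy (17). So along the flow (18),
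$$\dot A_\alpha=k\big[2E_j^\alpha(E_j^\alpha-H_j)+H_j^2-(E_j^\alpha)^2\big]A_\alpha=k\,(H_j-E_j^\alpha)^2A_\alpha.$$
Hence $\|A_\alpha\|$ is nondecreasing in $t$. By (19) and (23), $A_\alpha\to s_jA_{\alpha'}(\boldsymbol x')$, whose norm is at most one. This proves the bound for generic $\boldsymbol x$, and for all $\boldsymbol x$ by continuity.

The components $f_\beta=(e_\beta,A_\alpha)$ are bounded by one and satisfy
$$\partial_lf_\beta=k(E_l^\alpha-E_l^\beta)f_\beta+(\partial_le_\beta,A_\alpha).$$
For $\beta\ne\alpha$, choose $l$ with $E_l^\alpha\ne E_l^\beta$, and integrate over a short interval in the direction of decay. This gives $f_\beta=O(1/k)$, locally uniformly in $\boldsymbol x$. Since $(\partial_le_\alpha,e_\alpha)=0$, we also get $\partial_lf_\alpha=O(1/k)$. So it suffices to treat one generic $\boldsymbol x$.

The operators $\varepsilon H_j$ and $H_l$, for $l\ne j,j+1$, are analytic near the endpoint of the flow. At that endpoint, $(\frac32,E^{\alpha'})$ is a simple joint eigenvalue, with eigenvector $s_je_{\alpha'}$. By (19), $e_\alpha$ agrees for $t$ near $\tau$ with the analytic perturbation of this eigenvector, up to sign. Each coordinate of $\boldsymbol x(t)$ is eventually monotone, so $\int^\tau\|\dot e_\alpha\|\,dt<\infty$.

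Since $|\dot f_\alpha|\le\|\dot e_\alpha\|$, we have for every $t<\tau$
$$\Big|\,|f_\alpha(\boldsymbol x)|-|(e_{\alpha'},A_{\alpha'})(\boldsymbol x')|\,\Big|\le O_t(1/k)+\int_t^\tau\|\dot e_\alpha\|.$$
Let $k\to\infty$ and then $t\to\tau$. $\blacksquare$

We can now prove the central estimate. It needs no separation of the points.

**Proposition 8.** *For all $N$, $\alpha$, $\boldsymbol x\in\Omega_0$, and $\operatorname{Re}k\ge0$,*

$$1\le\big\|e^{-kU_\alpha(\boldsymbol x)}\Psi_\alpha(k\,|\,\boldsymbol x)\big\|\le(2N)^N.\tag{29}$$

*Proof.* The vectors $A_\alpha^*=e^{-kU_\alpha}\Psi_\alpha$ are dual to the $A_\alpha$. So the lower bound follows from $\|A_\alpha\|\le1$.

Fix $\boldsymbol x$, and let $d(k)$ be the determinant of the $A_\beta$ in an orthonormal basis. By Lemmas 6 and 7, it is holomorphic and nonzero on the closed half-plane, with $|d|\le1$. So $-\log|d|$ is a nonnegative harmonic function. It equals the Poisson integral of its boundary values plus a multiple of $\operatorname{Re}k$.

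The boundary values are bounded by Lemma 6. The multiple is zero, because $|d(k)|\to1$ as $k\to+\infty$ by Lemma 7. Thus $1/d$ is bounded, and by Cramer's rule so is $A_\alpha^*$. By the Phragmén–Lindelöf principle, $\|A_\alpha^*\|$ is at most its supremum on the imaginary axis, and that is at most $(2N)^N$. $\blacksquare$

### D. From vectors to connectivity weights

Here we prove Theorem 2. Let $k>1/2$, and let $\boldsymbol x$ be $\delta$-separated. By (4) and (27),
$$\Pi_\alpha=Z_{\Psi_\alpha}/(b_1\cdots b_N),\qquad\log(b_1\cdots b_N)=O(N\Lambda).$$
In view of (29), it suffices to show that

$$\delta^{CN}\|\Psi_\alpha(\boldsymbol x)\|\le Z_{\Psi_\alpha}(\boldsymbol x)\le2^N\|\Psi_\alpha(\boldsymbol x)\|.\tag{30}$$

The upper bound is the Cauchy–Schwarz inequality. For the lower bound, we use the notation of Lemma 5 with $\Psi=\Psi_\alpha$. By item 3, $F>0$.

Solving (25) recursively gives $F_S=\sum_{S'\subset S}c_{SS'}\partial_{S'}F$, where $\partial_{S'}=\prod_{l\in S'}\partial_l$. The coefficient $c_{SS'}$ depends only on the $x_l$ with $l\in S$, so the recursion never differentiates it. Hence $\sum_{S'}|c_{SS'}|\le(CN/\delta)^{|S|}$ on the complex polydisk of radius $\delta/4$ about $\boldsymbol x$. Taylor's formula in $\boldsymbol t$ now gives
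$$\hat\Psi=\sum_{|S|\le N}F_S\prod_{l\in S}(t_l-x_l)=\sum_{|S|\le N}\boldsymbol c_S\,\partial_SF,$$
with holomorphic vectors $\boldsymbol c_S$ of norm at most $\delta^{-CN}$ on this polydisk.

Let $\mathcal B\subset\Omega_0$ be the ball about $\boldsymbol x$ of radius $\delta^{C_0}$, with $C_0$ large. By (24), $\hat\Psi$ stays within $\frac12\|\hat\Psi(\boldsymbol x)\|$ of $\hat\Psi(\boldsymbol x)$ on $\mathcal B$. Let $\chi$ be a product of tent functions, with total mass one, on the cube inscribed in $\mathcal B$. Integration by parts and Cauchy's estimates give
$$\tfrac12\|\hat\Psi(\boldsymbol x)\|\le\Big\|\int\chi\hat\Psi\Big\|\le\sum_S\int\|\partial_S(\chi\boldsymbol c_S)\|\,F\le\delta^{-CN}\int_{\mathcal B}F.$$

Summing (26) over $j$ shows that $f=\Delta^kF$ satisfies $\nabla^2f=(\nabla^2\Delta^k/\Delta^k)f$. So $\nabla^2f\le K^2f$ on $\mathcal B$, where $K=\delta^{-C}$ does not depend on $C_0$. The mean $M(r)$ of $f$ on the sphere of radius $r$ therefore obeys $M'(r)\le K^2\int_0^rM$. It follows that $M(r)\le f(\boldsymbol x)\cosh Kr$.

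For large $C_0$, we have $Kr\le1$, the factor $\Delta^k$ varies by at most a factor of two on $\mathcal B$, and $\mathcal B$ has volume at most one. Hence $\int_{\mathcal B}F\le CF(\boldsymbol x)$. This proves (30) and Theorem 2. $\blacksquare$

### E. Extremal length

**Proposition 9.** *There is an absolute constant $C$ such that, for $\delta$-separated $\boldsymbol x$,*

$$-CN\Lambda\log2N\le\pi\operatorname{Ext}_\alpha+4U_\alpha\le CN\Lambda.\tag{31}$$

A small change of $\boldsymbol x$ and $\delta$ is realized by a quasiconformal map with dilatation near one. So $\operatorname{Ext}_\alpha$ is continuous, and we may assume that $\boldsymbol x$ is generic.

Let $g_q(z)=\sum_u\log\max(|z-u|,\delta/4)$. This is the mean of $\log|q|$ on the circle of radius $\delta/4$ about $z$. Define $g_w$ in the same way, and put
$$h=2g_q-g_w,\qquad W=\sum_jh(x_j)-2\sum_uh(u).$$
Thus $h$ is a smoothed version of $-\log|R'|$, and $h(\bar z)=h(z)$.

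On the span of $p$ and $q$, we use the Hermitian norms $\langle y\rangle_z=(|y(z)|^2+|y'(z)|^2+|y''(z)|^2)^{1/2}$. Let $G(z)^2$ be the Gram determinant of $p,q$ in this norm. Appendix A proves the following estimates.

**Lemma 10.** *Let $y\ne0$ be in the span of $p$ and $q$.*

*(a) If $|z-z'|\le\delta$, then $\langle y\rangle_z\approx\langle y\rangle_{z'}$. On $[x_j,x_{j+1}]$, the oscillation of $\log\langle y\rangle$ is at most $\lambda_j$, where $\lambda_j\ge\Lambda$ does not depend on $y$ and $\sum_j\lambda_j\le CN\Lambda$.*

*(b) About each $x_j$ there is a circle of radius less than $\delta/4$ on which $|y|\approx\langle y\rangle_{x_j}$.*

*(c) We have $e^{g_q}\approx\langle q\rangle$ and $e^{g_w}\approx G\approx|w|+|w'|$.*

*(d) All roots of $q$ satisfy $|u|<10N$, and $|h(z)|\le C$ for $|z|\ge11N$.*

By (a) and (c), the oscillation of $h$ is $O(\Lambda)$ on disks of radius $\delta$ and $O(\lambda_j)$ on $[x_j,x_{j+1}]$. Let $c(z)q$ be the orthogonal projection of $p$ onto $q$ in the norm $\langle\cdot\rangle_z$. The number $c(z)$ is real for real $z$. By (c) and Pythagoras,

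$$\frac{\langle p-cq\rangle_z}{\langle q\rangle_z}\approx e^{-h(z)}+|c-c(z)|\qquad\text{for all }c\in\mathbb C.\tag{32}$$

The pair $(c(z),e^{-h(z)})$ is a variant of Epstein's map into hyperbolic space. By (a) and (32), $|c(z)-c(z')|\lesssim e^{-h(z)}$ whenever $|z-z'|\le\delta$. It follows that, for $z,z'\in[-1,1]$,

$$|c(z)-c(z')|\lesssim e^{-s}\quad\text{if a path on which }h\ge s\text{ joins }z\text{ to }z'.\tag{33}$$

Indeed, by (d) we may keep the path inside the disk of radius $11N$ after lowering $s$ by a constant. The squares of a $\delta/4$-grid that meet the path then contain a chain from $z$ to $z'$ with at most $\delta^{-C}$ members.

For the chord $\gamma$ from $x_a$ to $x_b$, let $h_\gamma$ be the supremum of $\min h$ over paths from $x_a$ to $x_b$ in $\overline{\mathbb H}$. Put
$$L_\gamma=h(x_a)+h(x_b)-2h_\gamma,\qquad L=\sum_\gamma L_\gamma.$$
We prove Proposition 9 in four steps.

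**Step 1: the energy of $h$.** By (15), the vector $(q',q'')$ is proportional to $(w,w')$ at each root $u$. So Lemma 10(c) gives

$$|q'(u)/w(u)|\approx e^{g_q(u)-g_w(u)}.\tag{34}$$

Also, $2\log\Delta=\sum_jg_w(x_j)+O(N\Lambda)$ and $\sum_ug_w(u)=\sum_jg_q(x_j)$. Inserting these facts into (10) gives the first relation in

$$W=-4U_\alpha+O(N\Lambda),\qquad\int_{\mathbb H}|\nabla h|^2=\pi W+O(N\Lambda).\tag{35}$$

The second relation is Green's formula on $\mathbb C$. Indeed, $h$ vanishes at infinity, and $\nabla^2h/2\pi$ has mass $2$ on the circle of radius $\delta/4$ about each $u$ and mass $-1$ on the one about each $x_j$.

**Step 2: a lower bound on extremal length.** Extend any path from $B_a$ to $B_b$ radially to $x_a$ and $x_b$. The extended path contains a point with $h\le h_\gamma$. So the variation of $h$ along the original path is at least $L_\gamma-C\Lambda$.

For every metric $\rho$, (7) gives $\operatorname{Ext}_\alpha\ge2\sum\operatorname{dist}_\rho(B_a,B_b)-\int\rho^2$. Take $\pi\rho$ to be the local Lipschitz constant of $h$, which equals $|\nabla h|$ almost everywhere. Then

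$$\pi\operatorname{Ext}_\alpha\ge2L-W-CN\Lambda.\tag{36}$$

**Step 3: an upper bound on extremal length.** For the chord $\gamma$ from $x_a$ to $x_b$, put $y_a=p-R(x_a)q$ and $y_b=p-R(x_b)q$. Choose the sign so that $\pm y_a/y_b>0$ on $\gamma$. In the union of $\gamma$ and its two adjacent faces, let $\Sigma_\gamma$ be the set where $\pm y_a/y_b$ has positive real part.

The function $\log(\pm y_a/y_b)$ maps $\Sigma_\gamma$ conformally onto a horizontal strip of width $\pi$, whose ends correspond to $x_a$ and $x_b$. The sets $\Sigma_\gamma$ are disjoint. Indeed, within one face, $R$ maps them to hyperbolic half-planes based on disjoint boundary arcs.

Apply Lemma 10(b) to $y_a$ at $x_a$ and to $y_b$ at $x_b$. On the first circle, $|y_a/y_b|\gtrsim\langle y_a\rangle_{x_a}/\langle y_b\rangle_{x_a}$. On the second, $|y_a/y_b|\lesssim\langle y_a\rangle_{x_b}/\langle y_b\rangle_{x_b}$. The two ends of $\Sigma_\gamma$ beyond these thresholds are connected and avoid the respective circles. So they lie in $B_a$ and $B_b$. Between them is a rectangle whose length $r_\gamma$ satisfies
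$$e^{r_\gamma}\lesssim\frac{\langle y_a\rangle_{x_b}\langle y_b\rangle_{x_a}}{\langle y_a\rangle_{x_a}\langle y_b\rangle_{x_b}}.$$

Since $h_\gamma\le\min(h(x_a),h(x_b))$, equations (32) and (33) give
$$\frac{\langle y_a\rangle_{x_b}}{\langle q\rangle_{x_b}}\lesssim e^{h(x_a)-h_\gamma}\,\frac{\langle y_a\rangle_{x_a}}{\langle q\rangle_{x_a}},$$
and likewise with $a$ and $b$ exchanged. Hence $r_\gamma\le L_\gamma+C\Lambda$.

Averaging over the horizontal segments of the rectangle gives $\operatorname{dist}_\rho(B_a,B_b)^2\le(r_\gamma/\pi)\int_{\Sigma_\gamma}\rho^2$ for every $\rho$. By the Cauchy–Schwarz inequality,

$$\pi\operatorname{Ext}_\alpha\le L+CN\Lambda.\tag{37}$$

**Step 4: comparison of $L$ with $W$.** Together, (36) and (37) give $L\le W+CN\Lambda$. So (31) follows from (35)–(37) once we show $L\ge W-CN\Lambda\log2N$. Equivalently, we must show that

$$\sum_uh(u)\ge\sum_\gamma h_\gamma-CN\Lambda\log2N.\tag{38}$$

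Let $D_\gamma$ be the face immediately under $\gamma$, and let $u_\gamma$ be the unique pole of $R$ on its boundary. The pole of the unbounded face is $\infty$. So among the $u_\gamma$, each real root of $q$ occurs once and each root in $\mathbb H$ occurs twice. Therefore $\sum_uh(u)=\sum_\gamma h(u_\gamma)$.

We now use the standard heavy-child decomposition of a tree. Among the other chords bounding $D_\gamma$, if there are any, choose one that encloses the most points. Remove the open interval under it from $[x_a,x_b]$, and call the remainder $I_\gamma$. This set contains all vertices of $D_\gamma$. Let $\lambda(\gamma)$ be the sum of the $\lambda_j$ with $[x_j,x_{j+1}]\subset I_\gamma$.

Consider the nested chords above a fixed interval $[x_j,x_{j+1}]$. If this interval lies in $I_\gamma$, then either $\gamma$ is the innermost of them, or the next one encloses at most half as many points. Hence
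$$\sum_\gamma\lambda(\gamma)\le(1+\log_2N)\sum_j\lambda_j\le CN\Lambda\log2N.$$

Put $s=h_\gamma-C\lambda(\gamma)$, with $C$ so large that $h\ge s$ on $I_\gamma$. It remains to show that $h(u_\gamma)\ge s-C\Lambda$.

We also have $h\ge s$ on some path from $x_a$ to $x_b$. With $c_0=c(x_a)\in\mathbb R$, equations (32) and (33) give $\langle p-c_0q\rangle_v\lesssim e^{-s}\langle q\rangle_v$ at each vertex $v$ of $D_\gamma$. By Lemma 10(b) for $q$, each vertex is therefore surrounded by a small circle on which $|R-c_0|<\eta$, where $\eta=\delta^{-C}e^{-s}$.

The set $\{z\in\overline{D_\gamma}:|R(z)-c_0|\ge\eta\}$ is connected, contains $u_\gamma$, and avoids these circles. There are two cases.

* *The set lies inside the circle about some vertex $v$.* Then $h(u_\gamma)\ge h(v)-C\Lambda\ge s-C\Lambda$.

* *The set contains no vertex.* Then it meets $\partial D_\gamma$ within a single edge. So the branch of $R^{-1}$ that sends $\infty$ to $u_\gamma$ continues across this edge to a univalent function on the exterior of the disk of radius $\eta$ about $c_0$. This branch omits $x_1$ and $\infty$. By Koebe's theorem and Lemma 10(d), the residue of $R$ at $u_\gamma$ has modulus at most $4\eta|u_\gamma-x_1|\lesssim e^{-s}$. On the other hand, this modulus equals $|w(u_\gamma)|/|q'(u_\gamma)|^2$, which is $\gtrsim e^{-h(u_\gamma)}$ by (34) and Lemma 10(c). Again $h(u_\gamma)\ge s-C\Lambda$.

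This proves (38) and Proposition 9. $\blacksquare$

### F. Crossing probabilities and regular polygons

*Proof of Theorem 1.* Inequality (8) follows from (11) and (31). It also bounds the denominator of (6) above by $e^{O(N\Lambda)}$, since $C_N\le4^N$.

For a lower bound on the denominator, let $\beta$ join $2i-1$ to $2i$ for every $i$. The half-disks with diameters $[x_{2i-1},x_{2i}]$ are disjoint. The function $\log[(z-x_{2i-1})/(z-x_{2i})]$ maps each one onto a strip of width $\pi/2$, in which $B_{2i-1}$ and $B_{2i}$ are a distance $O(\Lambda)$ apart. As in Step 3, $\operatorname{Ext}_\beta\le CN\Lambda$. Now (8) gives (9). $\blacksquare$

*Proof of Theorem 3.* Appendix B shows that $N^{-2}\operatorname{Ext}_{\alpha_N}\to\mathcal E(\mu)$ whenever $\mu_{\alpha_N}\to\mu$ along a sequence with $N\to\infty$. By (9), we then have
$$N^{-2}\log P_{\alpha_N}\to-\frac\pi\kappa\,\mathcal E(\mu).$$
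There are at most $4^N$ connectivities, and the space of probability measures on $\partial\mathbb D\times\partial\mathbb D$ is compact. This gives the upper bound for closed sets.

For the lower bound on open sets, we must approximate each $\mu\in\mathcal M$ along all values of $N$. Given a connectivity with $M$ arcs, replace each arc by $\lfloor N/M\rfloor$ parallel arcs, and add fewer than $M$ arcs between neighbors. This moves its measure by $O(1/M+M/N)$ in transport distance. A diagonal choice gives the required sequence. Finally, $\mathcal M$ is closed and (12) is a supremum of continuous functions, so $\mathcal E$ is lower semicontinuous. $\blacksquare$

*The rainbow connectivity.* Put $\epsilon_j=1$ for $j\le N$ and $\epsilon_j=-1$ for $j>N$. By Rolle's theorem, all $2N-2$ critical points of $\sum_j\epsilon_j\log(z-x_j)$ are real. So this function is a Schwarz–Christoffel map of $\mathbb H$ onto a slit strip. The image consists of $N$ strips of width $\pi$, one for each arc of the rainbow.

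Use these strips as in Step 3. Use the function $\sum_j\epsilon_j\log\max(|z-x_j|,\delta/4)$ as in Step 2, bounding its variation along a path by the difference of its end values. The two bounds agree, and they give
$$\pi\operatorname{Ext}_{\text{rainbow}}=-2\sum_{i<j}\epsilon_i\epsilon_j\log|x_i-x_j|+O(N\Lambda).$$

For the regular polygon, replacing $x_j$ by $z_j$ changes this sum by $O(N\log N)$, because $\sum_j\epsilon_j=0$. Grouping the pairs by their cyclic distance $d$, we obtain, up to $O(N\log N)$,
$$\sum_{d=1}^{N}(2N-4d)\log\Big(2\sin\frac{\pi d}{2N}\Big)=2N^2\int_0^1(1-2s)\log\Big(2\sin\frac{\pi s}2\Big)ds+O(N\log N).$$
The series $\log(2\sin\frac{\pi s}2)=-\sum_{r\ge1}\cos(\pi rs)/r$ shows that the integral equals $-7\zeta(3)/(2\pi^2)$. With (9), this gives (13).

## III. Summary

For every $\kappa\in(0,8)$, we have compared each connectivity weight with two quantities that do not depend on $\kappa$. The first is the resultant of a real rational function (Theorem 2). The second is the extremal length of the connectivity (Theorem 1). The comparison is uniform over all $C_N$ connectivities, so it gives the large deviations of the whole crossing pattern in a regular polygon (Theorem 3).

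All three theorems rest on the bound (29). Its lower half comes from monotonicity along the SLE$_0$ flow. Its upper half comes from the loop-counting matrix (5), which at imaginary $\kappa$ is proportional to a positive Gram matrix.

We do not claim that the error terms are optimal. Our results concern the connectivity of the curves, and we have not proved a limit shape for the curves themselves.

## Appendix A: Local estimates for the rational function

Here we prove Lemma 10. Every $y$ in the span of $p$ and $q$ solves
$$y''=\frac{w'}{w}y'-vy,\qquad v=\frac{p''q'-p'q''}{w}=\Big(\frac{w'}{2w}\Big)^2-\Big(\frac{w'}{2w}\Big)'-T.$$
Thus $v$ has at most simple poles, and $|v|\le2m^2$ by (21).

Near $x_j$, write this equation as $(z-x_j)y''=ay'+by$. The functions $a$ and $b$ are holomorphic for $|z-x_j|\le\delta/2$, and $a(x_j)=1$. By the maximum principle, they are bounded there by $\delta^{-C}$. The Taylor coefficients at $x_j$ obey
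$$r(r-2)y_r=\sum_{i=1}^r\big[(r-i)a_i+b_{i-1}\big]y_{r-i}.$$
By induction, there is $K=\delta^{-C}$ with

$$|y_r|\le K^r\langle y\rangle_{x_j}\qquad\text{for all }r.\tag{A1}$$

**(a)** By (A1), $\langle y\rangle_z$ is within a factor of two of $\langle y\rangle_{x_j}$ on a disk of radius $\delta^{C_1}$ about $x_j$, for a large constant $C_1$. Outside these disks, $\langle y\rangle\approx\nu$, where $\nu=|y|+|y'|/(1+m)$. The differential equation and the bound $|\nabla m|\le m^2$ give $|\nabla\log\nu|\le C(1+m)$.

Separation implies
$$m(z)\le\frac1{\min_j|z-x_j|}+\frac{C\log2N}\delta.$$
So two points outside the disks and at most $2\delta$ apart are joined, outside the disks, by a path with $\int(1+m)|dz|\le C\Lambda$. This proves the first claim. The second holds with
$$\lambda_j=C\Lambda+C\int_{x_j+\delta/2}^{x_{j+1}-\delta/2}m,$$
because each of the $2N$ terms of $m$ contributes $O(\Lambda)$ to the sum of these integrals.

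**(b)** Consider the four radii $\varrho=10^{-i}\delta^{C_2}$, with $0\le i\le3$. The ratio of any two of $|y_0|$, $|y_1|\varrho$, $|y_2|\varrho^2$ lies in $(1/3,3)$ for at most one of these radii. So at some radius, the largest term is at least three times each of the others. On that circle, the quadratic Taylor polynomial has modulus at least a constant times $\varrho^2\langle y\rangle_{x_j}$. By (A1), the remainder is at most $2(K\varrho)^3\langle y\rangle_{x_j}$, which is negligible for large $C_2$. The upper bound on $|y|$ follows from (a).

**(c)** Since $g_q$ is a circle mean, (a) gives $e^{g_q}\lesssim\langle q\rangle$. Conversely, on the disk of radius $\delta/(8N)$ about $z$, the product formulas give $|q|\le e^{1+g_q(z)}$ and $|w|\le e^{1+g_w(z)}$. Cauchy's estimates then give $\langle q\rangle\lesssim e^{g_q}$ and $|w|+|w'|\lesssim e^{g_w}$.

This disk contains a circle about $z$ on which $m\lesssim1$. By the maximum principle, the polynomial $vw$ also satisfies $|vw|\lesssim e^{g_w}$ at $z$. Since $G^2=|w|^2+|w'|^2+|vw|^2$, we get $G\lesssim e^{g_w}$.

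For the reverse bounds, note that at most one $x_j$ lies within $\delta/4$ of $z$. If none lies within $\delta^{C_1}$, then $|w|\approx e^{g_w}$. Otherwise $|w'|\approx e^{g_w}$.

**(d)** By (21), $|T|\le3N^2$ on $|z|=2$. By (14) and the maximum principle, $|T(z)|\le48N^2|z|^{-4}$ for $|z|\ge2$. The solution $\psi=q/\sqrt w$ tends to one at infinity, so along rays it satisfies
$$\psi(z)=1+\int_z^\infty(s-z)T(s)\psi(s)\,ds.$$
Hence $|\psi-1|\le\exp(24N^2/|z|^2)-1<1/2$ for $|z|\ge10N$. Both claims follow, since $h$ is a circle mean of $2\log|\psi|$. $\blacksquare$

## Appendix B: Convergence of extremal lengths in regular polygons

Suppose that $\mu_{\alpha_N}\to\mu$. We transport (7) to $\mathbb D$. The image of $B_j$, which we still call $B_j$, lies within $C/N$ of $z_j$. It contains all points of $\mathbb D$ within $N^{-3}/C$ of $z_j$.

For continuous $\rho$, we have $\operatorname{dist}_\rho(B_a,B_b)=\operatorname{dist}_\rho(z_a,z_b)+O_\rho(1/N)$. Hence
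$$\liminf N^{-2}\operatorname{Ext}_{\alpha_N}\ge\mathcal E(\mu).$$

For the reverse inequality, let $\rho$ be any Borel metric of area one, and fix a small $\eta>0$. Let $v$ be uniform in the disk of radius $\eta$ about the origin, and put
$$\rho_\eta(z)=(1-2\eta)\,\mathbb E\,\rho\big((1-2\eta)z+v\big).$$
This metric is continuous, is bounded by $1/\eta$, and has area at most one. The $\rho_\eta$-length of a path is the mean $\rho$-length of its image under $z\mapsto(1-2\eta)z+v$.

Join $(1-2\eta)z_j+v$ to $B_j$ by a straight segment aimed at $z_j$. The mean $\rho$-length of this segment is at most $C\int_{\Gamma_j}\rho(z)|z-z_j|^{-1}\,d^2z$. Here $\Gamma_j$ is the inward cone at $z_j$ with half-angle $\pi/6$, restricted to $N^{-3}/C\le|z-z_j|\le3\eta$.

A point at distance $s$ from $\partial\mathbb D$ lies in at most $C(1+Ns)$ of these cones, and for each of them $|z-z_j|$ is comparable to $s$. Therefore
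$$\int_{\mathbb D}\Big(\frac1N\sum_j\frac{\mathbf 1_{\Gamma_j}}{|z-z_j|}\Big)^2\le C\Big(\eta+\frac{\log N}N\Big).$$
By the Cauchy–Schwarz inequality,
$$\frac1N\sum_{\{a,b\}\in\alpha_N}\operatorname{dist}_\rho(B_a,B_b)\le\int\operatorname{dist}_{\rho_\eta}d\mu_{\alpha_N}+C\Big(\eta+\frac{\log N}N\Big)^{1/2}.$$

For fixed $\eta$, the functions $\operatorname{dist}_{\rho_\eta}$ are uniformly bounded and uniformly Lipschitz. So the integral is at most $\mathcal E(\mu)^{1/2}+o(1)$, uniformly in $\rho$. Taking the supremum over $\rho$, then $N\to\infty$, and then $\eta\to0$ gives $\limsup N^{-2}\operatorname{Ext}_{\alpha_N}\le\mathcal E(\mu)$. $\blacksquare$
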